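# The Pokrovsky–Talapov law and Airy fluctuations of the frozen boundary for stepped surfaces at positive temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Perfect matchings of the hexagonal lattice are the ground states of the tilted solid-on-solid model. We study this model at small positive temperature, where no exact solution is known. We show that its surface tension obeys the Pokrovsky–Talapov law, with the predicted universal coefficient. We then prove that the level lines at the edge of a facet converge to the Airy line ensemble. This holds in any domain under a local condition at a single scale. We verify the condition for a surface of size $N$ whose boundary values jump by a small multiple of $N$. The edge of the facet then has Tracy–Widom fluctuations of order $N^{1/3}$.

## 1. Introduction

A *stepped surface* is an integer-valued function on $\mathbb Z^2$ that is monotone in each coordinate. Its restrictions to consecutive diagonals interlace, so it encodes a perfect matching of the hexagonal lattice. The *solid-on-solid* (SOS) model gives every function $h:\mathbb Z^2\to\mathbb Z$ the weight $\exp(-\beta\sum_{y\sim y'}|h_y-h_{y'}|)$. With monotone boundary values and $\beta=\infty$ it is a uniform perfect matching. We take $\beta$ large but finite.

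Large random matchings have a limit shape, with flat facets separated from a liquid region by a frozen boundary. Boutillier and Li [BL] computed this curve for contracting square-hexagon lattices by means of Schur functions; see [KO, ADPZ] for polygons. At a generic point of the curve, the shape leaves the facet with exponent $3/2$ [ADPZ]. The fluctuations there are described by the Airy process for the Aztec diamond [J], for plane partitions [FS], and for lozenge tilings of polygons [AH1]. Recent work treats the rough-smooth boundary of the two-periodic Aztec diamond [CDF] and domain-wall vertex models [L, V]. All of these models are exactly solvable.

Both phenomena are expected to survive at positive temperature. The exponent $3/2$ corresponds to a cubic term in the surface tension at small slope. It was predicted by Gruber and Mullins [GM] and by Pokrovsky and Talapov [PT], and the universal form of its coefficient appears in [AAY]. Airy fluctuations of a facet edge were predicted in [FPS, FSh]. On the rigorous side, the linear term of the surface tension is identified in [MS]. A single level line near a wall is analysed in [IST, CKL], and finitely many percolation interfaces in [D]. The difficulty is that level lines interact through the thermal fluctuations of the facet. This interaction can be attractive, and the number of lines is proportional to the size of the system.

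We prove both predictions for the SOS model at low temperature.

- Theorem 4.2 gives the cubic term of the surface tension, in every direction.
- Theorem 7.1 applies to any domain and any boundary values. If the surface is close to the predicted edge profile in one box, then its level lines converge to the Airy line ensemble, with deterministic centering.
- Theorem 8.1 is an unconditional application to a surface with up to $\rho_0N$ level lines.

To our knowledge these are the first results of either kind for a non-integrable surface with a thermally fluctuating facet. We do not treat the three-dimensional Ising model, and our centering constants are not explicit.

The central estimate compares any number of level lines with independent ones. It is built on Sheffield's cluster swapping [S]. We then descend to the Airy scale by an improvement of flatness in the style of Savin [Sa], and identify the limit through the characterization of Aggarwal and Huang [AH2]. Those authors proposed combining their theorem with an edge version of the multiscale argument of [A].

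Section 2 sets up contours and describes a single level line, and Section 3 contains the decoupling estimate. We compute the free energy in Section 4 and a limit shape in Section 5. Section 6 is the multiscale analysis of the frozen boundary. Section 7 identifies the fluctuations, and Section 8 treats the example.

## 2. Combinatorics

This section collects the properties of contours and shows that a single level line is a random walk. Throughout, $\beta$ is fixed and larger than an absolute constant. The constants $c,C$ may depend on $\beta$. We omit integer parts.

### 2.1. Contours

For $y\in\mathbb Z^2$ put $t=y_1+y_2$ and $x=y_2-y_1$. We call $t$ time and draw $x$ vertically. A *row* is a set $\{t=\text{const}\}$. Distances are measured by $\max(|\Delta t|,|\Delta x|)$.

An *SOS field* in a finite set $\Lambda$ has the weights of Section 1 and fixed values outside $\Lambda$. A random function is *Gibbs in $R$* if it is an SOS field conditionally on its values outside $R$.

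The energy is submodular, so fields with ordered boundary values admit an ordered coupling. Apply the four functions theorem [AD] to a field and to its translate by an integer $k\ge0$. For any events $A,B$ this gives
$$\mathbb P(A)\,\mathbb P(B)\le \mathbb P\big(\{h\wedge(h'+k):h\in A,\ h'\in B\}\big).\tag{2.1}$$

Join each site to its two neighbours in its row. This turns $\mathbb Z^2$ into a triangulation, to which all notions of connectivity refer. The dual hexagonal lattice has *long* edges, dual to edges of $\mathbb Z^2$, and *short* edges, which cross the rows.

Orient the boundary of $\{h\ge j\}$ so that this set is on the right. It is a union of disjoint simple curves, the *contours of level $j$*. The length $|\gamma|$ of a contour counts its long edges, and the energy of $h$ is the total length of its contours. Two curves are *compatible* if they neither cross nor use an edge in opposite directions. The families of contours of height functions are exactly the pairwise compatible families, with multiplicities allowed.

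A contour is a *bubble* if it is closed and encloses only sites of $\Lambda$. Otherwise it is a *step*. We write $\bar h$ for the function obtained by erasing all bubbles. Given all other contours, the multiplicity of a bubble $\gamma$ is either zero or geometric with ratio $e^{-\beta|\gamma|}$. Hence, given the steps, the bubbles are dominated by independent geometric multiplicities.

We use the Peierls estimate in the following form. Take closed oriented dual walks in a simply connected part of $\Lambda$. Mark $s$ of their long edges and leave $s'$ unmarked. Subtracting their winding numbers from $h$ shows that
$$\mathbb P(\text{the marked edges, with orientation and multiplicity, lie on contours})\le e^{-\beta(s-s')}.\tag{2.2}$$

There will always be a large scale $T$, and the regions considered have diameter at most $T^2$. Put $\ell=\log^2T$. A probability is *negligible* if it is $O(T^{-A})$ for every $A$. A *chain* is a sequence of sites with consecutive distances at most $2\ell$.

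**Lemma 2.1.** *In a convex part of $\Lambda$, the following hold outside a negligible event.*

*(a) An arc of a contour, of length $s\ge\ell$, has its ends at distance at least $s/2$.*

*(b) Let $R$ be a parallelogram of duration $L\ge\ell^2$, with vertical sides of length at most $L/100$. Suppose that $\bar h<j$ along its top and $\bar h\ge j$ along its bottom. Then exactly one arc in $R$ of a step of level $j$ meets the middle three quarters of $R$. Two sites of the middle half that are within distance $2\ell$ and on the same side of this arc are joined, on that side, by a path of diameter at most $C\ell$.*

*Proof.* For (a), close the arc by a shortest path and sum (2.2) over all arcs.

In (b), all arcs end on the vertical sides. By (a), an arc that returns to the side from which it started cannot reach the middle three quarters. At least one arc crosses $R$. If several do, two of them have opposite directions. Joining these along the sides gives a walk that is excluded by summing (2.2). For the last assertion, take a shortest path between the two sites. Between its first and last crossings of the arc, follow the arc instead. This detour has length $O(\ell)$ by (a). ∎

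In the next lemma the fields may have random boundary values, and may be conditioned on an event whose probability is bounded below. Their domains either contain the $\ell$-neighbourhood of $R$ or are strips as in Section 2.2. The proof is a disagreement coupling [BM].

**Lemma 2.2.** *Let $h,H$ be Gibbs in $R$. They can be coupled, with $H$ independent of $h|_{R^c}$, so that the following holds outside a negligible event. If $y\in R$ and $\bar h(y)$ exceeds all values of $\bar H$ within distance $\ell$ of $y$, then there is a chain from $y$ along which $\bar h>\bar H$. It ends within $2\ell$ of a site of $R^c$ at which $h>H$. The statement with reversed inequalities also holds.*

*Proof.* Sample the fields independently, and explore the components of $\{h>H\}$ that meet $R^c$. On the boundary of the unexplored set we have $h\le H$. Resample both fields in that set, using an ordered coupling. Every component of $\{h>H\}$ now meets $R^c$.

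Suppose that a connected set of diameter $\ell$ is covered by interiors of bubbles of the two fields. Then there is a connected family of bubbles of total length $s\ge\ell$, and one field carries half of this length. There are at most $C^s$ such families near a given site, with $C$ absolute. The event is therefore negligible, whatever the coupling.

The component of $y$ in $\{\bar h\ge\bar h(y)\}$ has diameter at least $\ell$, since $\bar h$ has no bubbles. It thus contains a site within distance $\ell$ of $y$ that is enclosed by no bubble, and $h>H$ there. Follow a path in $\{h>H\}$ from this site to $R^c$, and keep the sites enclosed by no bubble. ∎

### 2.2. A Single Step

Consider the strip $\{|t|<T\}$. Let the boundary values on each of the rows $\pm T$ decrease from $n$ to $0$ as $x$ increases. There are then $n$ steps $\boldsymbol\gamma=(\gamma_1,\dots,\gamma_n)$, numbered from the top. We truncate the strip at $|x|\le W$ and let $W\to\infty$.

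Let $q(\boldsymbol\gamma)$ be the total weight of the functions with these steps, divided by the partition function for $n=0$. The cluster expansion [KP] for the gas of bubbles gives
$$q(\boldsymbol\gamma)=\exp\Big(-\beta\sum_j|\gamma_j|-\sum_{\mathcal C}\varphi(\mathcal C)\Big).\tag{2.3}$$
The last sum is over the clusters of bubbles in the strip that contain a bubble incompatible with some $\gamma_j$. The clusters with a given connected support $S$ have total $|\varphi|$ at most $e^{-\beta|S|/2}$.

The next statement belongs to Ornstein–Zernike theory [DKS, CIV]. We give the short proof available at low temperature. We write $\Delta\gamma$ for the displacement of $\gamma$.

**Proposition 2.3.** *For $b$ in a neighbourhood of $[-1,1]$ there are $\theta_b\in\mathbb R^2$ and $\sigma_b>0$, analytic in $b$, with the following properties. For a step with fixed start and free end, the law*
$$\mathbf P(\gamma)=Z^{-1}q(\gamma)e^{\theta_b\cdot\Delta\gamma}$$
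*has $c\le Z\le C$. It is the law of a concatenation of pieces, which is Markov at their junctions, called breaks. Given the past, the size of the next piece has exponential tails. Put $\xi=(x-bt)/\sigma_b$. Starting from any break, and over any duration $L\ge1$:*

*(W1) the oscillation of $\xi$ satisfies $\mathbf Ee^{\lambda\,\mathrm{osc}\,\xi}\le Ce^{C\lambda^2L}$ for $0\le\lambda\le c$;*

*(W2) $\xi$ can be coupled with a standard Brownian motion so that they differ by at most $L^{1/3}$, except with probability $Ce^{-L^c}$.*

*Proof.* Group the clusters in (2.3) by their support $S$. Add $e^{-\beta|S|/2}$ to the term of $S$ for each vertex shared by $S$ and $\gamma$. The resulting terms $\Psi(S,\gamma)$ are nonnegative, and depend only on the edges of $\gamma$ that meet $S$. The addition is compensated by a factor $1-o_\beta(1)$ for each vertex of $\gamma$. Expanding $\prod_S(1+(e^{\Psi}-1))$, we obtain positive weights on steps decorated by sets $S$.

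Cut a decorated step at every row that is crossed once by $\gamma$ and by no decoration. The weight factorizes over the pieces. The *size* of a piece is its length, decorations included.

Write the tilt as $(\theta_1,\theta_2)$ in the coordinates $y$, and put $p_i=e^{\theta_i-\beta}$. Assume that $0.9\le p_1+p_2\le1.1$ and $|\log(p_2/p_1)|\le3\beta/2$. Long edges directed forward in time have weights $p_1,p_2$. Backward edges have weight at most $3e^{-\beta/2}$.

Every interior row of a piece is crossed backward or is crossed by a decoration. A piece of size $s\ge2$ therefore has weight at most $e^{-c\beta s}$, and there are at most $C^s$ such pieces, with absolute constants. The total weight $F(\theta)$ of the pieces is thus analytic and close to $p_1+p_2$. On the curve $F=1$ it defines a probability law with exponential tails. Set
$$b=\frac{\mathbf E\Delta x}{\mathbf E\Delta t},\qquad \sigma_b^2=\frac{\mathbf E(\Delta x-b\Delta t)^2}{\mathbf E\Delta t}>0 .$$
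Along the curve, $db/d\theta_x=\sigma_b^2$, where $\theta_x$ is the coefficient of $x$ in the tilt.

At $p_2/p_1=e^{-3\beta/2}$, the pieces containing an edge that increases $y_2$ contribute $O(e^{-3\beta/2})$ to $\mathbf E\Delta y_2$. The piece with increments $(1,0),(0,-1),(1,0)$ has weight of order $e^{-\beta/2}$. Hence $\mathbf E\Delta y_2<0$, that is, $b<-1$. By symmetry $b>1$ at the other end of the curve.

In the strip only the first and last pieces have modified weights, and they obey the same bounds. By the renewal theorem, the total weight of $k$ remaining rows converges exponentially fast to a positive constant. So, apart from the two end pieces, $\mathbf P$ has bounded density with respect to independent pieces. This density is $1+O(e^{-ck})$ for the pieces that end at least $k$ rows before time $T$.

Now (W1) follows from Doob's inequality. For (W2), apply the strong approximation [KMT] to the increments of $\xi$. The time elapsed after $k\le L$ pieces is within $L^{0.6}$ of its mean, up to an admissible exceptional event. The Brownian modulus of continuity finishes the proof. ∎

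The *step free energy* $\mathsf f(b)$ is the limit of $-(2T)^{-1}\log\sum q(\gamma)$, where the sum is over steps with both ends fixed on a line of slope $b$. Moving one end by $o(T)$ changes the sum by a factor $e^{o(T)}$. It follows that
$$\mathsf f(b)=\theta_b\cdot(1,b),\qquad \mathsf f''(b)=\sigma_b^{-2}.\tag{2.4}$$
All slopes below lie in a fixed small neighbourhood of $[-1,1]$, on which our estimates are uniform. Up to lattice symmetries, this covers every direction.

## 3. Decoupling of Steps

We now compare $n$ interacting steps with $n$ independent ones. Fix the starting points and put
$$\tilde q(\boldsymbol\gamma)=q(\boldsymbol\gamma)\prod_jZ^{-1}e^{\theta_b\cdot\Delta\gamma_j}.$$
An *ensemble* is obtained by restricting each end to a bounded interval and normalizing $\tilde q$. It is an SOS field with random boundary values.

Choose $C_0\ge10$ so that the total length exceeds $C_0nT$ with $\mathbf P^n$-probability at most $e^{-nT}$. For a set $\mathcal A$ of compatible families, let $\mathcal A^D$ be the set of all $\boldsymbol\gamma'$, compatible or not, with the following property: for some $\boldsymbol\gamma\in\mathcal A$, each $\gamma_j'$ has the same endpoints as $\gamma_j$ and lies within distance $D$ of it.

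**Proposition 3.1.** *Let $D$ be large and $\varepsilon=e^{-D^{1/3}}$. Suppose that the families in $\mathcal A$ have total length at most $C_0nT$. Then*
$$\tilde q(\mathcal A)\le e^{\varepsilon nT}\,\mathbf P^n(\mathcal A^D).\tag{3.1}$$
*If in addition their steps are at mutual distance at least $D$, then*
$$\tilde q(\mathcal A)\ge e^{-\varepsilon nT}\,\mathbf P^n(\mathcal A).\tag{3.2}$$

*Proof.* In (3.2), only clusters of size at least $D$ meet two steps, so the bound follows from (2.3). For (3.1) we may take $\mathcal A$ finite and the strip truncated. We detach the steps one at a time.

*Detaching the top step.* Let $H$ have the steps $\boldsymbol\gamma$, and sample its bubbles conditionally on them. Let $g$ be an independent field with boundary value $1$. For an edge $yy'$ of $\mathbb Z^2$ put
$$E=|H_y-H_{y'}|+|g_y-g_{y'}|,\qquad E'=|H_y-g_{y'}|+|g_y-H_{y'}|.$$
Declare the edge open if an independent uniform variable $U_{yy'}\in[0,1]$ exceeds $e^{-\beta(E'-E)}$. This is possible only if $H-g$ has the same strict sign at both ends.

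In the joint weight of the two fields and the edges, a closed edge contributes $e^{-\beta\max(E,E')}$. This is unchanged when $H$ and $g$ are exchanged at one end. The contribution of an open edge is unchanged when they are exchanged at both ends.

Let $\mathcal O$ be the union of the open clusters of the boundary sites at which $H=0$. Exchange $H$ and $g$ on $\mathcal O$, and call the resulting fields $H'$ and $g'$. Their boundary values are $H\vee1$ and $H\wedge1$. So $g'$ has one step $\gamma_1'$, and $H'$ has steps $\gamma'_2,\dots,\gamma'_n$. The exchange preserves the weight. It is injective, because $\mathcal O$ can be read from the open edges. We have thus defined a Markov kernel $Q$ such that
$$\sum_{\boldsymbol\gamma}q(\boldsymbol\gamma)\,Q(\boldsymbol\gamma,\boldsymbol\gamma')\le q(\gamma'_1)\,q(\gamma_2',\dots,\gamma_n').\tag{3.3}$$

*The steps move little.* Call a site *noisy* if it is enclosed by a bubble of $H$ or $g$, or is an end of an edge with $U\le e^{-2\beta}$. Group the noisy sites into clusters by joining those within distance $10$.

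For $k\ge2$, the sets $\{H'\ge k\}$ and $\{\bar H\ge k\}$ agree at sites that are not noisy. Away from noisy sites, $g'=1$ below $\gamma_1$. Above $\gamma_1$ all edges between such sites are open, so $g'$ is locally constant there. Hence, for every $k$, each edge of $\gamma_k'$ is within distance $3$ of $\gamma_k$ or of a noisy site.

Put $d=\sqrt{D/2}$, and consider the following event:

1. no noisy cluster of diameter greater than $d$ comes within distance $10$ of $\gamma_1,\dots,\gamma_d$;
2. for every $k>d$, fewer than $k-1$ bubbles of $g$ enclose each site adjacent to $\gamma_k$.

On this event, $\gamma_k'$ is within $2d$ of $\gamma_k$ for $k\le d$, because it is connected and starts on $\gamma_k$. For $k>d$ we have $\gamma_k'=\gamma_k$, because $H<g<k$ at every site of $\mathcal O$ adjacent to $\gamma_k$. Domination by independent bubbles and Harris' inequality show that the event has probability at least
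$$\exp\Big(-C\sum_ke^{-\max(k,d)}|\gamma_k|\Big).$$

*Iteration.* Apply $Q$ to the remaining $n-1$ steps, and continue. By (3.3), the composed kernel sends $q$ to a measure bounded by $\prod_jq(\gamma_j')$.

If the above event occurs at every stage, each step moves at most $d$ times, and hence by at most $D$ in total. Its length then stays below $CD^2|\gamma_k|$ throughout. For each input, this happens with probability at least
$$\exp\Big(-Cde^{-d}D^2\sum_k|\gamma_k|\Big)\ge e^{-\varepsilon nT}.$$
The endpoints do not move, so the tilt is preserved and (3.1) follows. ∎

The closeness in (3.1) is one-sided, since $\gamma'_j$ may cut off a part of $\gamma_j$. Call an arc of a step a *fjord* if its length exceeds $100D$ and its ends are within distance $3D$. A family is *tame* if each step has length at most $10T$ and no fjord is longer than $\ell$. By Lemma 2.1(a), an ensemble is tame outside a negligible event.

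**Lemma 3.2.** *(a) In an ensemble, the probability that the family is tame and that the union of its fjords has total length at least $F$ is at most $\exp(CT^2e^{-D}-F/2)$. Here lengths are summed over the steps.*

*(b) Let $\gamma'$ have the endpoints of $\gamma$ and lie within distance $D$ of it. Every point of $\gamma$ is within $CD$ of $\gamma'$ or of the convex hull of a fjord. If $\gamma$ is tame, every point of $\gamma$ is within $CD+\ell$ of $\gamma'$.*

*Proof.* (a) There are fjords, disjoint along each step, of total length at least $F/2$. They lie in a region of area $O(T^2)$. Close each one by a shortest path. By (2.2), a given collection of total length $s$ occurs with probability at most $e^{-0.9\beta s}$. Multiply by $e^{s-F/2}$ and sum over all collections.

(b) Assign to each vertex of $\gamma'$ a vertex of $\gamma$ within distance $D$, fixing the endpoints. Each edge of $\gamma'$ then gives a loop. It consists of this edge, two short segments, and an arc of $\gamma$ that either has length at most $100D$ or is a fjord. These loops sum to $\gamma'-\gamma$. So a site lying on different sides of $\gamma$ and $\gamma'$ is surrounded by one of them. Every edge of $\gamma\setminus\gamma'$ is adjacent to such a site. ∎

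**Corollary 3.3.** *Fix $n$, and rescale $(t,\xi)$ by $(T,\sqrt T)$. Suppose that the starting points of an ensemble converge to distinct points, and that its end intervals converge to disjoint intervals of positive length in the same order. Then its steps converge in law, in the Hausdorff metric, to the graphs of Brownian motions conditioned not to meet and to end in these intervals.*

*Proof.* Take $D=\log^6T$. Then $\varepsilon T\to0$, and tame steps have no fjords. By Lemma 3.2(b) and (W2), the bounds (3.1) and (3.2) have the same limit on Brownian continuity sets. ∎

## 4. Free Energy

In this section we compute the cost of keeping the steps in order, and deduce the Pokrovsky–Talapov law.

Let $K$ be large and let $r=\sqrt{K/T}$ be small. In *local units*, $t$ is multiplied by $r^2$ and $\xi$ by $r$, so the strip becomes $|t|<K$. With $c_1>0$ small, put
$$m=\min(K,1/r)^{c_1},\qquad \tau=\sqrt m,\qquad D=r^{-1/4}.$$
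The distance $D$ is always measured in lattice units. Note that $\varepsilon KT\le K^2/m$.

Under $\mathbf P$, let $X(t)$ be the position, in local units, at the first break at or after time $t$. Split time into *blocks* of length $\tau$, and the steps into *groups* of $m$ consecutive ones. A *cell* is a group together with a block. It *starts well* if each of its steps has a break within $D$ of the start of the block.

In local units, (W1) holds for $\lambda\le m^3$. In a cell that starts well, (W2) couples the steps with independent Brownian motions, with error at most $m^{-2}$. This fails with probability at most $e^{-m^3}$. We include in the failure event any piece of size greater than $D$.

**Lemma 4.1.** *Let $|v|\le C$, $g\ge c$ and $p=\pi^2/(3g^3)$. Under $\mathbf P^m$, condition on the past of a cell that starts well.*

*(a) Let $y_1>\dots>y_m$ be affine functions on the block, with gaps at least $g$ and slopes $v+O(1/\tau)$. Suppose that each $X_j$ starts within $1/m$ of $y_j$. With probability at least*
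$$\exp\Big(-m\tau\Big(\frac{v^2}2+\frac{\pi^2}{6g^2}+Cm^{-1/10}\Big)\Big),$$
*the following hold. Each $X_j$ ends within $1/m$ of $y_j$, and the next cell starts well. The steps stay between $y_1+g/2$ and $y_m-g/2$, at distance at least $D$ from these curves and from each other.*

*(b) Let $w$ be the initial diameter of the group. Let $\mathcal U$ be the event that $X_j\ge X_{j+1}-m^{-2}$ throughout the block, for all $j$. Then*
$$\mathbf E\Big[1_{\mathcal U}\exp\Big(v\sum_j\Delta X_j-\tau pw\Big)\Big]\le\exp\Big(m\tau\Big(\frac{v^2}2-\frac{\pi^2}{2g^2}+Cm^{-1/10}\Big)\Big).$$

*Proof.* The failure of the coupling can be ignored in (a). It can also be ignored in (b), by (W1) and the Cauchy–Schwarz inequality. We therefore work with Brownian motions. By the Karlin–McGregor formula, $k$ motions killed on meeting or on leaving an interval of length $L$ have lowest eigenvalue
$$E_0=\frac{\pi^2}{2L^2}\sum_{i\le k}i^2.$$

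(a) Put $g'=\min(g-4/m,\sqrt\tau)$, $L=mg'$ and $z_j=(j-\frac12)g'$. By orthogonality of the discrete sine transform, the square of the normalized ground state at $z$ is $2g'^{-m}$. The spectral expansion of the heat kernel on the diagonal has nonnegative terms. So independent bridges from $z$ to $z$ stay ordered and inside $(0,L)$ with probability at least
$$(2\pi\tau)^{m/2}g'^{-m}e^{-\tau E_0}\ge e^{-\tau E_0}.$$

Impose this event on the bridge parts of our motions. Independently, require each motion to end within $1/(2m)$ of its target. This has probability at least $cm^{-2}e^{-\tau v^2/2}$ for each motion. The margin $g-g'$ gives the required separation.

(b) Girsanov's theorem removes $v$ and gives the factor $e^{m\tau v^2/2}$. If $w\ge3mg/2$ or $g\ge m$, nothing more is needed. Otherwise, shift the $j$th motion down by $4jm^{-2}$, so that the motions do not meet on $\mathcal U$.

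The probability that more than $m^{0.9}$ of them move by $m^{0.9}$ is at most $e^{-m^2}$. In the remaining case, some $k=m-m^{0.9}$ of them stay in a fixed interval of length $L=w+3m^{0.9}$. There are at most $2^m$ choices of these motions. The heat kernel at time $1$ has $L^2$ norm at most $1$, so each choice has probability at most $L^{k/2}e^{-(\tau-1)E_0}$. By convexity,
$$E_0\ge k\,\frac{\pi^2}{6(L/k)^2}\ge k\,\frac{\pi^2}{2g^2}-pL.$$
This gives the claim. ∎

Let $\mathsf s(b,\rho)$ be the *surface tension* for the boundary values $\lfloor\rho(bt-x)\rfloor$. It is the limit of minus the logarithm of the partition function per unit area $dt\,dx$. The limit exists by subadditivity and does not depend on the shape of the domain.

**Theorem 4.2 (Pokrovsky–Talapov law).** *There is $c>0$ such that, uniformly in $b\in[-1,1]$, as $\rho\downarrow0$,*
$$\mathsf s(b,\rho)=\mathsf s(b,0)+\mathsf f(b)\,\rho+\frac{\pi^2}{6\,\mathsf f''(b)}\,\rho^3+O(\rho^{3+c}).$$

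*Proof.* Fix $r=\sigma_b\rho$, and let $T\to\infty$ with $n=K=r^2T$. Let $\Pi$ be the parallelogram $\{|t|<T,\ 0<bt-x<n/\rho\}$. It carries $n$ steps, with spacing $1$ in local units.

Replacing the strip by $\Pi$ in (2.3) costs a factor $e^{O(T)}$, and so does a bounded change of the boundary values. By (2.4), it is thus enough to show that
$$\log\tilde q(\mathcal E)=-2K^2\big(\pi^2/6+O(m^{-1/10})\big).\tag{4.1}$$
Here $\mathcal E$ is the event that the steps stay in $\Pi$ and end within $1/m$ of their prescribed positions.

For the lower bound, apply Lemma 4.1(a) to every cell, with $v=0$ and $g=1$, and then use (3.2).

For the upper bound, apply Lemmas 2.1(a) and 3.2(a) to the field in $\Pi$; their proofs are unchanged. They allow us to restrict to tame families whose fjords have total length at most $K^2$. Now use (3.1). Outside an event of $\mathbf P^n$-probability $e^{-mK^2}$, the pieces larger than $D$ have total size at most $m^2K^2$.

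Call a cell *regular* if, for each $j$ in its group, no fjord of $\gamma_j$ and no such piece of $\gamma_j'$ comes within $CD$ of its block. At most $K^2/m^3$ cells are irregular. Let $X_j$ refer to $\gamma'_j$, and let $\tilde X_j(t)$ be the highest crossing of row $t$ by $\gamma_j$. The $\tilde X_j$ are ordered. In a regular cell, Lemma 3.2(b) gives
$$|X_j-\tilde X_j|\le CD^2r\le m^{-2}/2.\tag{4.2}$$
So $\mathcal U$ holds in every regular cell, and in each block the diameters $w$ of the regular cells sum to at most $K(1+1/m)$.

Fix the set of regular cells; there are at most $2^{2K^2/(m\tau)}$ choices. Apply Lemma 4.1(b) to these cells in order of time, with $v=0$ and $g=1$. Markov's inequality gives the exponent $2K^2(\pi^2/3-\pi^2/2+O(m^{-1/10}))$, which is (4.1). ∎

## 5. Existence of Limit Shape

We next construct fields whose steps, including the top one, follow an explicit family of curves. They will serve as barriers.

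A *frame* $(T,K,\mathsf a,b)$ is the system of coordinates
$$\Big(\frac tT,\ \frac{x-\mathsf a-bt}{\sigma_b\sqrt{KT}}\Big).$$
When $\mathsf a=0$, these are local units divided by $K$. Fix $a>1$, and define
$$\frac2\pi\int_{G(s)}^1\sqrt{1-z^2}\,dz=s,\qquad R(t)=\sqrt{2(a^2-t^2)/a},\qquad Y(s,t)=R(t)G(s)$$
for $0\le s\le1$ and $|t|\le1$. Put $p=\pi^2/(3|Y_s|^3)$. Since $R''=-4/R^3$, we have
$$Y_{tt}+p_s=0,\qquad p(0,t)=p(1,t)=0.\tag{5.1}$$
The functions $Y$, $Y_t$, $Y_{tt}$ and $Y_s^{-2}$ are Hölder continuous with exponent $1/2$.

**Theorem 5.1.** *There is $c_0>0$ such that the following holds whenever $\delta=\max(1/K,r)^{c_0}$ is small enough in terms of $a$. There is an ensemble of $K$ steps whose $j$th step, in frame coordinates, starts and ends within $\delta$ of $Y(j/K,\cdot)$. Except with probability $e^{-K^{1/3}}$ plus a negligible term, the $j$th step stays within $\delta$ of $Y(j/K,\cdot)$ for every $j\le K/2$.*

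*Proof.* Work in local units, with $y_j(t)=KY(j/K,t/K)$. Start the steps at the nearest lattice positions to $y_j(-K)$, and restrict their ends to within $1/m$ of $y_j(K)$.

Index the groups by $i$, and the blocks by their initial times $t_l$. Let $v_{il},g_{il},p_{il}$ be the values of $Y_t,|Y_s|,p$ at $(im/K,t_l/K)$. Apply Lemma 4.1(a) to the chords of the $y_j$, taking for $g$ the smallest gap adjacent to a member of the group. With (3.2), this shows that the ensemble has mass at least
$$\exp\Big(-m\tau\sum_{i,l}\Big(\frac{v_{il}^2}2+\frac{\pi^2}{6g_{il}^2}\Big)-CK^2m^{-1/10}\Big)\ge e^{-CK^2}.\tag{5.2}$$

*A priori bounds.* As in the proof of Theorem 4.2, restrict to tame families whose fjords have total length at most $K^2$. Use (3.1), and define $X_j$, $\tilde X_j$ and regular cells as before.

Split time also into *windows* of length $K/m^4$. By (W1) with $\lambda=m^2$ and with $\lambda=m^3$, we may discard an event of $\mathbf P^K$-probability $e^{-mK^2/4}$ and assume that
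$$\sum_j\mathrm{osc}\,\gamma'_j\le K^2/m\ \text{ on every window},\qquad \max_j\mathrm{osc}\,\gamma_j'\le K^2/m^2\ \text{ on the whole strip}.\tag{5.3}$$
Let $\tilde X_j^\pm$ be the highest and lowest points of $\gamma_j$ in a window. They are ordered in $j$. By Lemma 3.2(b) and (5.3), for any $t$ in that window,
$$\sum_j|\tilde X_j^\pm-X_j(t)|\le CK^2/m.\tag{5.4}$$

*Summation by parts.* Consider
$$\mathcal W=\sum_{i,l}v_{il}\sum_{j\in i}\Delta_lX_j-\tau\sum_{(i,l)\text{ regular}}p_{il}w_{il}.$$
We claim that
$$\mathcal W\ge m\tau\sum_{i,l}\Big(v_{il}^2-\frac{\pi^2}{3g_{il}^2}\Big)-CK^2/m.\tag{5.5}$$

By (4.2), in a regular cell $w_{il}\le\tilde X_{(i-1)m}(t_l)-\tilde X_{im}(t_l)+m^{-2}$, where $\tilde X_0=\tilde X_1$. Insert this bound in all cells, which only decreases $\mathcal W$. Sum by parts in $l$ in the first term, and in $i$ in the second. The boundary terms in time are fixed up to $O(K)$. Those in $i$ vanish by (5.1). What remains is
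$$-\frac\tau K\sum_{j,l}(Y_{tt}+p_s)(j/K,t_l/K)\,X_j(t_l)=0,$$
up to three errors:

- Replacing $\tilde X_{im}$ by the average over a group costs $Cm\max(\tilde X_1-\tilde X_K)$.
- Replacing $\tilde X$ by $X$ costs $CK^2/m$, by (5.4).
- Discretizing the coefficients costs $C(m/K)^{1/2}\sum_j\max|X_j|$.

By (5.3), all three are $O(K^2/m)$. So, up to this error, the lower bound for $\mathcal W$ does not depend on the configuration. Evaluating it at $X=\tilde X=y$ gives (5.5).

*The inner steps.* Apply Lemma 4.1(b) in the regular cells with $v=v_{il}+\phi_{il}$, where $|\phi_{il}|\le m^{-1/20}$. In the irregular cells use (W1), at a total cost $\exp(Cm\tau K^2/m^3)$. Combine this with (5.5) and divide by (5.2). We find that
$$\exp\Big(\sum_{i,l}\phi_{il}\sum_{j\in i}\Delta_l(X_j-y_j)\Big)$$
has integral at most $\exp(CK^2m^{-1/10})$ over the configurations under consideration, relative to the mass of the ensemble.

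Take $\phi=\pm m^{-1/20}$ on an interval $J$ of groups and on the blocks before $t_l$, and $\phi=0$ elsewhere. By Markov's inequality, outside relative mass $e^{-K}$,
$$\Big|\sum_{j\in J}(X_j-y_j)(t_l)\Big|\le CK^2m^{-1/20}\qquad\text{for all }J\text{ and }l.$$
Put $k_0=Km^{-1/40}$. Use intervals of $k_0/2$ steps on either side of a given $j$, together with (5.4) and the ordering. This shows that $\gamma_j$ stays within $CKm^{-1/80}$ of $y_j$ for $k_0\le j\le K-k_0$. By ordering, the lower bound extends to $j<k_0$.

*The top steps.* We return to lattice units. Fix a tangent line to the concave curve $y_0$, raised by a sufficient multiple of $m^{-1/80}\sqrt{KT}$. Near and above it, $\bar h\le k_0$. Suppose inductively that $\bar h\le k$ near and above a parallel line, which we call the base. Put $w=A(k_0k)^{1/4}\sqrt T$, with $A$ a large constant.

Let $H$ be an ensemble of $2k$ steps, with the slope of the base, whose ends are evenly spread between heights $2w$ and $3w$ above it. Confine these steps to disjoint corridors of width of order $w/k$, and use (3.2) with $D=\sqrt{w/k}$. This shows that the mass of $H$ is at least $e^{-Ck^2}$.

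By (3.1), Lemma 3.2(b) and (W1), the tame families in which more than $k/2$ steps leave the band $[w,4w]$ have mass at most $\exp(Ck^2-ckw^2/T)$. Their probability is therefore at most $e^{-\sqrt{k_0}}$.

Outside this event, apply Lemma 2.2 in the region between the base and height $20T$. We have $\bar h\le k\le\bar H$ near the base, and $\bar h=0$ near the top by tameness. On the boundary rows, $h=0\le H$. So there is no chain as in the lemma, and $\bar h\le\lfloor k/2\rfloor$ near and above height $5w$.

Iterate down to $k=0$. The total rise is at most $C\sqrt{k_0T}=Cm^{-1/80}\sqrt{KT}$. Doing this for $m$ tangent lines bounds $\gamma_1$ from above, and completes the proof. ∎

## 6. Frozen Boundary

This section shows that a surface close to the edge profile at one scale stays close to it at all smaller scales, down to the Airy scale. Until Proposition 6.3, $(t,x)$ denotes frame coordinates. Put $\hat h=\bar h/K$, $Q=[-1,1]^2$, $Q'=[-\frac12,\frac12]^2$ and
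$$\Phi(t,x)=\frac1{3\pi}(-2x-t^2)_+^{3/2}.$$
A field whose domain contains $Q$ is *$\epsilon$-flat* in the frame if
$$\Phi(t,x+\epsilon)\le\hat h(t,x)\le\Phi(t,x-\epsilon)\quad\text{on }Q.$$

For $P=(\alpha_0,\alpha_1,\lambda,\nu)$, let $\Phi_P$ be the function whose level line $s>0$ is
$$x=\alpha_0+\alpha_1t-\frac\lambda2(t^2-\nu t^3)-\frac12\lambda^{-1/3}(1+\nu t)(3\pi s)^{2/3},\tag{6.1}$$
and which vanishes above these lines.

Call the frame *$\epsilon$-good* if the conclusions of Lemma 2.1 hold in $Q$, together with the following property. Let $|\alpha_0|,|\alpha_1|,|\lambda-1|,|\nu|\le\epsilon^{3/4}$ and $\kappa\in K^{-1}\mathbb Z\cap[-1,1]$. Then every site of $Q'$ with $\hat h>\Phi_P(t,x-\epsilon^{5/4})+\kappa$ is joined to the boundary of $Q'$ by a chain on which $\hat h>\Phi_P+\kappa$. We also require the statement with the inequalities and the shift reversed.

**Lemma 6.1.** *There is $A$ such that the following holds if $\epsilon$ is small and $\max(1/K,r)\le\epsilon^A$. For every event $F$ determined by $h$ outside $Q'$,*
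$$\mathbb P(F\text{ holds and the frame is not }\epsilon\text{-good})\le e^{-K^{1/4}}\mathbb P(F)+\text{negligible}.$$

*Proof.* We have $G(s)=1-2^{-5/3}(3\pi s)^{2/3}+O(s^{4/3})$. Hence, for bounded $(s,t)$,
$$\chi^{-2}\big[Y(\chi^3s,t_*+\chi t)-R(t_*)-\chi R'(t_*)t\big]\tag{6.2}$$
equals (6.1) up to $O(\chi^2)$, with $\alpha_0=\alpha_1=0$, $\lambda=4/R(t_*)^3$ and $\nu=\chi R'(t_*)/R(t_*)$.

Take $a=2$ and $\chi=\epsilon^{2/3}$. Apply Theorem 5.1 with duration $T/\chi$ and a number of steps of order $K/\chi^3$. We obtain $\nu$ by choosing $t_*\in[-\frac12,\frac12]$, and $\lambda$ by choosing the number of steps. We obtain $\alpha_0,\alpha_1$ by choosing the position and slope. The change of slope alters $\sigma_b$ by $O(r/\chi)$ only.

For large $A$, this gives a field $H$ that is Gibbs in $Q$, and whose steps in $Q$ follow (6.1) within $C\epsilon^{4/3}$. Shift it up by $\epsilon^{5/4}/2$, add $\kappa K$, and apply Lemma 2.2. Argue in the same way from below. A union bound over $\kappa$, and over a net of mesh $1/K$ for $P$, finishes the proof. ∎

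**Proposition 6.2.** *There are $\vartheta,\epsilon_0>0$ with the following property. Let $\epsilon\le\epsilon_0$ and $\max(1/K,r)\le\epsilon^A$. If $h$ is $\epsilon$-flat in an $\epsilon$-good frame, then it is $\epsilon/2$-flat in a frame with*
$$T'=\vartheta T,\quad K'=\vartheta^3K(1+O(\epsilon)),\quad \mathsf a'=\mathsf a+O(\epsilon\sqrt{KT}),\quad b'=b+O(\epsilon r).$$
*We may require that $K'$, $\mathsf a'/\sqrt{T'}$ and $b'\sqrt{T'}$ be integers.*

*Proof.* The statement is deterministic. Suppose that it fails along a sequence with $\epsilon_n\to0$, for a universal $\vartheta$ to be chosen below.

Put $u=\sqrt{-2x-t^2}$ and $\zeta=t+iu$. On the half-disc $\{|\zeta|<1/2,\ u>0\}$ define $w_n=(\hat h_n-\Phi)/\epsilon_n$. Flatness gives $|w_n|\le u/\pi+o(1)$, locally uniformly.

Perturbing the parameters of $\Phi$ by $\epsilon(\alpha_0',\alpha_1',\lambda',\nu')$ moves its level lines by
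$$\epsilon\Big[\alpha_0'+\alpha_1't-\frac{\lambda'}2\Big(t^2-\frac{u^2}3\Big)+\frac{\nu'}2(t^3-tu^2)\Big]+O(\epsilon^2).\tag{6.3}$$
To first order it changes $\Phi$ by $u/\pi$ times this quantity. Together with the constants, these variations span the space
$$\mathcal H=\mathrm{span}(1,\ \mathrm{Im}\,\zeta,\ \mathrm{Im}\,\zeta^2,\ \mathrm{Im}\,\zeta^3,\ \mathrm{Im}\,\zeta^4).$$
By Hermite interpolation at $\zeta_0$ and $\bar\zeta_0$, this space realizes every harmonic $2$-jet at any point $\zeta_0$ of the half-disc.

Goodness now gives the following property, for each $\psi\in\mathcal H$ and each closed disc $B$ in the half-disc.

(C) Every site $y\in B$ is joined to $\partial B$ by a path on which $w_n-\psi\ge(w_n-\psi)(y)-o(1)$. The same holds with the inequality and the error reversed.

We have used Lemma 2.1(b) to turn chains into paths. It is applied to each link, at the level of its lower end, or of its higher end in the reversed statement.

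*Compactness.* Pass to a subsequence along which the graphs of $w_n$ converge locally as closed sets. Suppose that the fibre of the limit over some $\zeta_0$ has maximum $M$ and minimum $M-d$, with $d>0$. Fix a small $\eta>0$. On a small disc $B$ of radius $\rho$ about $\zeta_0$, we have $M-d-\eta\le w_n\le M+\eta$ for large $n$.

Put $z=(\zeta-\zeta_0)/\rho$. For each twelfth root of unity $\omega$, choose $\psi_\omega\in\mathcal H$ within $O(\rho)$ on $B$ of
$$\mathrm{Re}\,(\bar\omega z+\tfrac1{10})^2-\tfrac1{100}.$$
Apply (C) with $\psi=-d\psi_\omega/4$, starting from a site $y_n\to\zeta_0$ at which $w_n\to M$. For small $\eta$ and $\rho$, along the resulting path we have $w_n>M-0.4d$ and $\mathrm{Re}(\bar\omega z+\frac1{10})^2>\frac1{200}$. The second inequality confines the path to a sector. It therefore reaches $\partial B$ within an angle of $50^\circ$ of $\omega$.

The twelve paths form a connected set that meets every half of $\partial B$. The same argument gives such a set on which $w_n<M-0.6d$. By planarity the two sets share a site, which is absurd. Hence $w_n$ converges locally uniformly to a continuous function $w$.

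*The limit is harmonic.* By (C), $w-\psi$ has no strict local extremum for any $\psi\in\mathcal H$. So $w$ is harmonic in the viscosity sense, and therefore harmonic. Since $|w|\le u/\pi$, it extends by odd reflection. Thus $v=\pi w/u$ satisfies
$$|v-v_2|\le C_1\vartheta^3\ \text{ for }|\zeta|\le4\vartheta,\qquad v_2=\alpha_0'+\alpha_1't-\frac{\lambda'}2\Big(t^2-\frac{u^2}3\Big).$$
The constant $C_1$ and the coefficients of $v_2$ have universal bounds.

*The edge.* It remains to control the region $x+t^2/2\ge-\vartheta^6/2$. For $|t_0|\le2\vartheta$, consider its part with $|t-t_0|\le\vartheta$ and $x\le1/4$. By (6.3), there are profiles $\Phi_{P^\pm}$ whose level lines are displaced by $\epsilon_n$ times
$$v_2\pm\Big[(C_1+1)\vartheta^3+C_2\vartheta^{-2}\Big((t-t_0)^2-\frac{u^2}3\Big)\Big]+o(1),\qquad C_2=\sup|v_2|+2.$$

For small $\vartheta$ and large $n$, we have $\Phi_{P^-}\le\hat h_n\le\Phi_{P^+}$ near the boundary of this part. On the top and the sides this follows from flatness. On the bottom, where $u=\vartheta^3$, it follows from $w_n\to w$. By goodness, the same inequalities hold inside, up to a shift $o(\epsilon_n)$. Now take $t=t_0$.

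We conclude that on $\{|t|\le2\vartheta,\ |x|\le2\vartheta^2\}$, the function $\hat h_n$ lies between the shifts by $\pm C\vartheta^3\epsilon_n$ of $\Phi_P$, where $P=(\epsilon_n\alpha_0',\epsilon_n\alpha_1',1+\epsilon_n\lambda',0)$.

Absorb the affine part into $\mathsf a',b'$, and take $K'=(1+\epsilon_n\lambda')^2\vartheta^3K$. In the new frame, $h_n$ is $C\vartheta\epsilon_n$-flat. Rounding and the change of $\sigma_b$ add $O(K^{-1/2}+r)=o(\epsilon_n)$. This is a contradiction once $C\vartheta<1/2$. ∎

**Proposition 6.3.** *There are $\epsilon_*,r_*>0$ with the following property. Consider SOS fields that are $\epsilon_*$-flat, with probability tending to $1$, in deterministic frames with $K\to\infty$ and $r\le r_*$. Put $\mathsf T=TK^{-1/3}$.*

*For each $\epsilon>0$ there are a constant $C_\epsilon$ and random $\mathsf a$, $b$ and $\lambda\in[\frac12,2]$ such that the following holds. For each $M$, with probability at least $1-\epsilon-o(1)$, every point of the initial box that has lattice coordinates $(\mathsf Ts,x)$ with $|s|\le M$, and lies on a step of level $k\le M$, satisfies*
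$$\Big|\frac{x-\mathsf a-b\mathsf Ts}{\sigma_b\sqrt{\mathsf T}}+\frac\lambda2s^2+\frac12\lambda^{-1/3}(3\pi k)^{2/3}\Big|\le\epsilon(s^2+k^{2/3})+C_\epsilon.\tag{6.4}$$

*Proof.* Put $T_j=\vartheta^jT$ and $\bar K_j=\vartheta^{3j}K=(T_j/\mathsf T)^3$. Let $J$ be the last index with $\bar K_J\ge K_*$, where $K_*$ is large in terms of $\epsilon$. With $\mu=\max(\frac12,\vartheta^{1/A})$, set
$$\epsilon_j=\epsilon_*\mu^j+\epsilon\mu^{J-j}.$$
Then $\epsilon_{j+1}\ge\epsilon_j/2$ and $\sum_j\epsilon_j\le C(\epsilon_*+\epsilon)$.

Apply Proposition 6.2 repeatedly, as long as the $j$th frame is $\epsilon_j$-good. The ratio $K_j/\bar K_j$ stays close to $1$. So the condition $\max(1/K_j,r_j)\le\epsilon_j^A$ holds if $r_*$ is small and $K_*$ is large.

The frames are random, so we must count them. Suppose that the construction has reached the $j$th frame. The boxes are nested, and $\bar h=0$ above the $j$th box inside the initial one. On each of the rows $\pm3T_j/4$, consider the highest point, in the lower three quarters of the initial box, that lies on a contour of diameter greater than $\ell$. These two points are determined by $h$ outside $\{|t|\le2T_j/3\}$. Outside a negligible event they lie in the $j$th box.

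For each value $K'$ of $K_j$, this leaves $O(K')$ choices of $(\mathsf a_j,b_j)$. By Lemma 6.1, the probability of ever meeting a frame that is not good is at most
$$\sum_{j\le J}\ \sum_{K'\ge\bar K_j/2}CK'e^{-K'^{1/4}}+o(1)\le\epsilon+o(1).$$
The negligible terms can be summed over all frames, because $T_j\ge T^{2/3}$.

Take $\mathsf a,b$ from the last frame, and put $\lambda=(K_J/\bar K_J)^{1/2}$. For given $(s,k)$, use flatness in the smallest frame with $T_j/\mathsf T\ge C(|s|+k^{1/3})$. Here $J-j$ stays bounded, so $\epsilon_*\mu^j\to0$. Summing the changes of parameters between $j$ and $J$ gives (6.4), with $C\epsilon$ in place of $\epsilon$. ∎

## 7. Airy Line Ensemble

We now identify the fluctuations of the steps. Let $\mathcal A_1>\mathcal A_2>\cdots$ be the stationary Airy line ensemble [CH]. The variable $\mathcal A_1(0)$ has the GUE Tracy–Widom law.

**Theorem 7.1.** *Consider SOS fields in arbitrary finite domains or strips, with deterministic boundary values. Suppose that they are $\epsilon_*$-flat, with probability tending to $1$, in deterministic frames with $K_N\to\infty$ and $K_N\le r_*^2T_N$.*

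*Then there are deterministic $a_N$, $b_N$ and $\mathsf T_N\asymp T_NK_N^{-1/3}$ with the following property. Under the map*
$$(t,x)\mapsto\Big(\frac t{\mathsf T_N},\ \frac{x-a_N-b_Nt}{\sigma_{b_N}\sqrt{\mathsf T_N/2}}\Big),$$
*the steps of levels $j=1,2,\dots$ converge jointly in law to the graphs of $\mathcal A_j(s)-s^2$. The convergence holds in the Hausdorff metric over compact time intervals.*

An infinite family of continuous, strictly ordered random curves has the *Brownian Gibbs property* if, on each interval and given everything else, its top $k$ curves are standard Brownian bridges conditioned to avoid each other and the next curve. We use the following theorem.

**Theorem 7.2 ([AH2]).** *Let $\mathcal L$ have the Brownian Gibbs property on $\mathbb R$. Suppose that for each $\epsilon>0$ there is $C_\epsilon$ such that*
$$\mathbb P\big(|\mathcal L_1(s)+2^{-1/2}s^2|\le\epsilon s^2+C_\epsilon\big)\ge1-\epsilon\qquad\text{for all }s.$$
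*Then $\mathcal L$ has the law of $2^{-1/2}(\mathcal A(s)-s^2)$ plus an independent random affine function.*

*Proof of Theorem 7.1.* We use the units $\mathsf T$ and $\sqrt{\mathsf T}$ of Proposition 6.3.

*Step 1: deterministic centering.* Let $X$ be the highest point of the first step on a row at a fixed rescaled time. We claim that $X$ minus its median is tight. Otherwise, along a subsequence, there are $\eta>0$, points $x_N$ and $R_N\to\infty$ such that both $\{X\le x_N\}$ and $\{X\ge x_N+R_N\}$ have probability at least $\eta$.

Let $y$ be the site of this row at height $x_N+1$. On the first event, $\bar h(y)=0$. On the second, (6.4) shows that $\bar h(y)\to\infty$ in probability. The difference $h(y)-\bar h(y)$ is tight. So for some $C$, and for every $M$, both $\{|h(y)|\le C\}$ and $\{h(y)\ge M\}$ eventually have probability at least $\eta/2$. By (2.1),
$$\mathbb P(|h(y)-k|\le C)\ge\eta^2/4\qquad\text{for all }0\le k\le M-C.$$
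This is impossible for large $M$.

Subtract the line through the medians at times $0$ and $1$, and divide by $\sigma_b$, where $b$ is the slope of this line. By (6.4), each step is now locally bounded in probability. Along a subsequence, the steps converge in law to closed sets $\Gamma_j$. Let $\overline\gamma_j$ and $\underline\gamma_j$ be their upper and lower envelopes.

*Step 2: the limits are continuous curves.* Fix $j$ and a compact time interval. Up to an event of small probability, $\Gamma_j$ lies well inside a fixed box in which $0\le\bar h\le k$, for some fixed $k$.

Let $I$ be an interval of length $L=2^{-i}$ with ends in $L^2\mathbb Z$. Take a line segment over $I$, inside the box, with end values in $L\mathbb Z$. By Corollary 3.3, there is an ensemble $H$ of $k$ steps that lie between heights $L^{0.4}$ and $2L^{0.4}$ above the segment, except with probability $C_k\exp(-c_kL^{-0.2})+o(1)$.

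Apply Lemma 2.2 to $h$ and $H+j-1$. It shows that any site with $\bar h\ge j$ at height at least $3L^{0.4}$ above the segment is joined to a vertical side over an end of $I$. The joining chain lies above the segment and has $\bar h\ge j$.

The number of segments is polynomial in $1/L$. We include the indicators of these events in the subsequential limit and use the Borel–Cantelli lemma. For all small $L$, and all such $I$,
$$\overline\gamma_j\le(\text{the chord of }\overline\gamma_j\text{ over }I)+CL^{0.4}\quad\text{on }I.\tag{7.1}$$

Apply (7.1) at distance $L^2$ from either end of $I$. Since $\overline\gamma_j$ is bounded, its increments on $L^2\mathbb Z$ are $O(L^{0.4})$. By chaining, its restriction to the dyadic times has a continuous extension. By (7.1) and upper semicontinuity, $\overline\gamma_j$ equals this extension. In the same way, $\underline\gamma_j$ is continuous.

Suppose that $\overline\gamma_j>\underline\gamma_j$ at some time. Using horizontal segments, we find a chain with $\bar h\ge j$ that runs near $\overline\gamma_j$ over a time interval. Over a subinterval, we find a chain with $\bar h<j$ that runs near $\underline\gamma_j$. By Lemma 2.1(b), both can be made into paths. Three arcs of level $j$ then cross a thin parallelogram, which contradicts the same lemma. So $\Gamma_j$ is the graph of a continuous function $\mathcal L_j$, and $\mathcal L_1\ge\mathcal L_2\ge\cdots$.

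*Step 3: the Gibbs property.* The law of $k$ non-intersecting Brownian bridges extends continuously to weakly ordered endpoints, and the curves remain distinct at interior times. Indeed, these are the eigenvalues of a Hermitian Brownian bridge whose endpoint is conjugated by a unitary matrix with the Harish-Chandra–Itzykson–Zuber weight.

Fix $k$, a compact interval $I$, and a continuous function $f$ on $I$. Assume that $\min(\mathcal L_k-f)$ and $\max(\mathcal L_{k+1}-f)$ have no atom at $0$; such $f$ are dense. Let $F$ be an event of positive probability that requires the following:

- $\mathcal L_k>f>\mathcal L_{k+1}$ on $I$;
- the end values of the top $k$ curves are within $\eta$ of given vectors;
- the data outside the top $k$ curves on $I$ lie in a given continuity set.

Let $R$ be the region above $f$, up to a high ceiling. Outside a negligible event, the steps are exactly the contours of diameter greater than $\ell$. So, for generic $\eta$, the event $F$ is the limit of events determined by $h$ outside $R$. Condition on these events. The field remains Gibbs in $R$.

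Let $H$ be an ensemble from Corollary 3.3 whose ends are between $2\eta$ and $3\eta$ above the given vectors. Condition its steps to stay above $f$, again through an event determined outside $R$. With probability tending to $1$, we have $\bar h\le\bar H$ within $2\ell$ of $\partial R$. Indeed, both functions equal $k$ near $f$, both vanish near the ceiling, and corresponding steps are strictly ordered near the two ends.

By Lemma 2.2, the top $k$ curves are dominated in the limit by those of $H$. The same argument works from below. Now let $\eta\to0$. On the event $\{\mathcal L_k>f>\mathcal L_{k+1}\}$, and given the outside data, the top $k$ curves are non-intersecting Brownian bridges conditioned to stay above $f$.

By (6.4), $\mathcal L_k\to-\infty$ as $k\to\infty$. So each time has a neighbourhood in which some constant separates $\mathcal L_k$ from $\mathcal L_{k+1}$, with $k$ as large as we wish. It follows that all the curves are strictly ordered at all times. We may then let $f$ decrease to $\mathcal L_{k+1}$ through a countable family. This gives the Brownian Gibbs property.

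*Step 4: there are no random parameters.* Let $\mathcal N(z)$ be the number of curves above $-z$ at a fixed time. Suppose that
$$\frac{\mathcal N(z)-\alpha(z)}{u(z)}\to\Xi\quad\text{in probability as }z\to\infty,\tag{7.2}$$
where $\alpha$ and $u\to\infty$ are deterministic. We claim that $\Xi$ is constant.

If not, there are $\xi_0$ and $\eta>0$ such that $\{\Xi<\xi_0\}$ and $\{\Xi>\xi_0+2\eta\}$ both have positive probability. Take large generic $z_1,z_2$ with $u(z_2)\ge10u(z_1)$. Let $y_1,y_2$ be the corresponding sites, and put $Z_i=(h(y_i)-\alpha(z_i))/u(z_i)$. Both $Z_i$ approximate $\Xi$ when first $N$ and then $z_1,z_2$ tend to infinity. Hence the events
$$A=\{Z_1,Z_2\ge\xi_0+2\eta\},\qquad B=\{Z_1,Z_2\le\xi_0,\ |Z_1-Z_2|\le\eta/4\}$$
have probabilities bounded below.

Apply (2.1) with $k=\lceil\eta u(z_1)\rceil$. Each function $h\wedge(h'+k)$ equals $h'+k$ at both sites, so it satisfies $Z_1-Z_2\ge\eta/2$. This event has probability tending to zero, a contradiction.

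*Step 5: conclusion.* By (6.4), there is a random $\lambda\in[\frac12,2]$ such that
$$\mathcal L_1(s)\sim-\frac{\lambda s^2}2\quad(|s|\to\infty),\qquad \mathcal N(z)\sim\frac{\sqrt\lambda\,(2z)^{3/2}}{3\pi}\quad(z\to\infty).$$
Step 4, with $u=z^{3/2}$, shows that $\lambda$ is deterministic. After a Brownian rescaling, (6.4) gives the hypothesis of Theorem 7.2. So $\mathcal L$ is a rescaled parabolic Airy line ensemble plus an independent affine function.

The number of Airy points above $-z$ has mean $\frac2{3\pi}z^{3/2}+O(1)$ and variance $O(\log z)$ [So]. Hence (7.2) holds with $u=\sqrt z$, and with $\Xi$ a positive multiple of the value of the affine function. Step 4, at times $0$ and $1$, shows that this function is deterministic.

Every subsequential limit is therefore an Airy line ensemble with three deterministic parameters. We fix $\mathsf T_N$ by matching the median gap between the first two steps at time $0$. We fix $a_N,b_N$ by matching the medians of the first step at times $0$ and $\mathsf T_N$. The whole sequence then converges. ∎

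## 8. Example

Finally, we verify the hypothesis of Theorem 7.1 for the simplest boundary values that create a facet edge. Consider the strip $\{|t|<N\}$, with boundary values $n$ where $x\le bt$ and $0$ where $x>bt$. At $\beta=\infty$ and for $|b|<1$, this is a uniform plane partition in a box of height $n$, that is, a uniform perfect matching of a hexagon.

**Theorem 8.1.** *Let $\beta$ be large, $b\in[-1,1]$ and $t_0\in(-1,1)$. There is $\rho_0>0$ with the following property. Suppose that $n\to\infty$ and $n\le\rho_0N$. Then, with time measured from $t_0N$, the steps converge to the Airy line ensemble in the sense of Theorem 7.1, with $\mathsf T_N\asymp Nn^{-1/3}$.*

*In particular, let $n=\lfloor\rho N\rfloor$ with $0<\rho\le\rho_0$. Then the edge of the facet has GUE Tracy–Widom fluctuations of order $N^{1/3}$, with correlations on the scale $N^{2/3}$.*

*Proof.* Work in the frame $(N,n,0,b)$. Take the ensemble of Theorem 5.1 with $a=1+\eta$, so that $R(\pm1)\le2\sqrt\eta$. Choose $\rho_0$ so small that $\delta<\sqrt\eta$ for large $n$.

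After shifts by $\pm3\sqrt\eta$, the boundary values of this ensemble lie above and below ours. The $j$th step bounds the component of $\{h\ge j\}$ attached to the lower boundary, so it is monotone in $h$. Hence, with probability tending to $1$, our $j$th step stays within $C\sqrt\eta$ of
$$\sqrt{2(1-t^2)}\;G(j/n)\qquad\text{for all }j\le n/2.$$

Magnify around the top of this shape at time $t_0$, as in (6.2). Use a frame with $T=\chi N$ and $K\asymp\chi^3n$, chosen so that $\lambda=1$. In this frame the field is flat with error
$$O\big(\chi+\chi^{-2}\sqrt\eta+\sqrt{\rho_0}\big).$$
Choose first $\chi$, then $\eta$, and then $\rho_0$, so that this error is below $\epsilon_*$ and $r\le r_*$. Theorem 7.1 now applies. ∎
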